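\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\supp}{supp}

\title{Box crossings and gluing for critical percolation\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in critical Bernoulli percolation on $\Z^3$, a box of size $n$ and of any fixed aspect ratio is crossed in the long direction with probability at least $n^{-o(1)}$. With the same precision, the one-arm probability is quasi-multiplicative, and the two-point function is its square, in every direction and inside any macroscopic domain. These results hold at every scale, use no unproved hypothesis, and remain valid below $p_c$ up to the correlation length. They imply the hyperscaling relations. The main tool is a gluing inequality which needs no sprinkling.
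\end{abstract}

\section{Introduction}

\subsection{Critical percolation in three dimensions}

Critical percolation on $\Z^d$ has no infinite cluster. Kozma and Nitzan \cite{KN} reduced this statement to a correlation inequality, which was proved by AI systems in 2026, see \cite{BR,Gou,OAI}. The next problem is to describe the large finite clusters. Let $\Lambda_n=\{-n,\dots,n\}^d$ and $\pi(n)=\PP_p[0\lr\partial\Lambda_n]$ (the notation is collected in \S\ref{sec:prelim}). The following is believed for $d<6$.

\begin{conjecture}\label{conj}
At $p_c$, boxes of fixed aspect ratio are crossed with probability bounded away from $0$ and $1$. Further, up to constant factors,
\[
\PP[0\lr x]\asymp\pi(|x|)^2\qquad\text{and}\qquad \pi(m)\,\PP[\Lambda_m\lr\partial\Lambda_n]\asymp\pi(n)\quad(m\le n).
\]
\end{conjecture}

For $d=2$ this follows from the Russo--Seymour--Welsh theorem \cite{Rus,SW}, and it is the starting point of Kesten's scaling theory \cite{Kes}. In high dimensions it is false \cite{Aiz,KNach}. For $d=3$, one side of each of the two relations follows from independence, and this leads to the hyperscaling \emph{inequalities}, see \cite{Tas,BCKS,Hut}. Borgs, Chayes, Kesten and Spencer \cite{BCKS} obtained hyperscaling assuming that the one-arm exponent exists and that crossing probabilities stay away from $1$. The second relation, quasi-multiplicativity, is a version of the hypothesis studied by Basu and Sapozhnikov \cite{BS}. For long-range percolation of low effective dimension, a theory of this kind was built by Hutchcroft \cite{HutLR}. For the nearest-neighbour model, the lower bounds that we know for a connection in a prescribed direction lose a power of the distance \cite{Cerf,BD}.

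There are two difficulties. Two large clusters which come close to each other need not meet, and without planarity it is hard to steer a cluster. The Grimmett--Marstrand theorem \cite{GM} and its quantitative version by Duminil-Copin, Kozma and Tassion \cite{DKT} join paths by increasing $p$, which is not allowed here.

\subsection{Box crossings and hyperscaling}

From now on $d=3$. We prove all the lower bounds in Conjecture \ref{conj} up to subpolynomial factors.

\begin{theorem}\label{thm:cross}
Let $p=p_c$. For every $\lambda\ge1$,
\[
\PP\big[\,[0,\lambda n]\times[0,n]^2\text{ is crossed in the first direction}\,\big]\ge n^{-o(1)}.
\]
More generally, let $D\subset\mathbb R^3$ be open and connected and let $D'\subset D$ be compact. Then, uniformly in $x,y\in nD'\cap\Z^3$,
\begin{equation}\label{eq:domain}
\PP[x\lr y\text{ in }nD]\ge n^{-o(1)}\pi(n)^2 .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:rel}
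Let $p=p_c$, and let $\C_0$ be the cluster of $0$. Uniformly in $x\in\partial\Lambda_n$ and $m\le n$,
\begin{align}
\PP[0\lr x]&=n^{o(1)}\pi(n)^2,\label{eq:two}\\
\pi(m)\,\PP[\Lambda_m\lr\partial\Lambda_n]&=n^{o(1)}\pi(n),\label{eq:qm}\\
\PP[\,|\C_0|\ge n^3\pi(n)\,]&=n^{o(1)}\pi(n).\label{eq:vol}
\end{align}
\end{theorem}

Since $\pi(n)\ge c/n$, we get in particular $\PP[0\lr x]\ge|x|^{-2-o(1)}$ for all $x$. No regularity of $\pi$ is assumed. If there are critical exponents, defined by
\[
\pi(n)=n^{-1/\rho+o(1)},\qquad\PP[0\lr x]=|x|^{-1-\eta+o(1)},\qquad\PP[|\C_0|\ge n]=n^{-1/\delta+o(1)},
\]
then the theorem reads as follows.

\begin{corollary}\label{cor}
If one of $\rho,\eta,\delta$ exists then all three exist, $1+\eta=2/\rho$ and $\delta+1=3\rho$. If moreover $\rho<\infty$, the expected number of clusters joining $\Lambda_n$ to $\partial\Lambda_{2n}$ is at most $n^{o(1)}$.
\end{corollary}

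\subsection{The correlation length}

For $p\le p_c$ let $\xi_p=\limsup_n\,(-n/\log\pi(n))$, so that $\xi_{p_c}=\infty$.

\begin{theorem}\label{thm:xi}
Theorem \ref{thm:cross} and the relations \eqref{eq:two} and \eqref{eq:qm} hold uniformly in $p\in[p_c/2,p_c]$ and $n\le\xi_p$, with $\pi$ evaluated at $p$. As $p\uparrow p_c$, for every integer $k\ge1$,
\[
\E_p|\C_0|^k=\xi_p^{3k+o(1)}\,\PP_p[0\lr\partial\Lambda_{\xi_p}]^{k+1}.
\]
In particular $\xi_p^{3+o(1)}=(\E_p|\C_0|^2)^2/(\E_p|\C_0|)^3$.
\end{theorem}

The last identity is the relation $d\nu=2\Delta-\gamma$. Let us say what is not proved. We do not replace $n^{o(1)}$ by constants, we do not bound crossing probabilities away from $1$, and we do not show that exponents exist. Nor do we compare the one-arm probabilities at $p$ and at $p_c$.

The proof has four steps.

\medskip\noindent{\bf Step 1.} Explore a cluster and follow the conditional probability that it contains a vertex $b$. We bound the quadratic variation of this martingale from below by a capacity of the explored set. The model for this is the Gaussian free field on a metric graph, where the two quantities are equal \cite{LW,DW}. We rely on the universal tightness theorem of Hutchcroft \cite{Hut}.

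\medskip\noindent{\bf Step 2.} We show that a cluster which crosses an annulus is about as likely to reach $b$ as a fixed path crossing the annulus. Step 1 reduces this to an upper bound on an energy. That bound is the same statement for the cluster explored from the other side. The best constant $\K$ in the statement is therefore bounded by a multiple of $\sqrt\K$.

\medskip\noindent{\bf Step 3.} At a scale $s$ where $r\pi(r)$ has been growing, the set of $z$ with $\PP[0\lr z]\approx\pi(s)^2$ is nearly stable under adding a point of a crossing cluster. This uses an inequality of Gladkov \cite{Gla}. The set is also invariant under reflections, and an entropy argument shows that it has $s^{3-o(1)}$ points.

\medskip\noindent{\bf Step 4.} We pass to all scales. This is where $d=3$ matters: a box of size $r$ is connected to distance $R$ with probability at least $c(r/R)^{(d-1)/2}$, and we need $cr/R$. A Harnack inequality, deduced from Step 2, then turns averaged bounds into pointwise ones.

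\medskip
Step 1 is \S\ref{sec:cap}, Step 2 is \S\ref{sec:glue}, Step 3 is \S\S\ref{sec:measure}--\ref{sec:regular} and Step 4 is \S\ref{sec:all}. The theorems are proved in \S\ref{sec:proofs}. The Kozma--Nitzan inequality is not used.

\section{Preliminaries}\label{sec:prelim}

We consider bond percolation with $p\in[p_c/2,p_c]$ and drop $p$ from the notation. Constants $c,C$ never depend on $p$. Let $|x|$ be the supremum norm, $\Lambda_n(x)=x+\Lambda_n$ and $\partial\Lambda_n=\{|x|=n\}$. Radii are rounded down. For $G\subset\Z^3$, let $\PP_G$ be percolation on the subgraph induced by $G$, let $\C_x$ be the cluster of $x$, and let $\tau_G(x,y)=\PP_G[x\lr y]$. We omit $G$ when $G=\Z^3$ and write $\tau(x)=\tau(0,x)$. The function $\pi$ always refers to $\Z^3$. Set
\[
\Pi(n)=\sum_{i=0}^n\pi(i),\qquad\chi(n)=\sum_{x\in\Lambda_n}\tau_{\Lambda_n}(0,x).
\]
Measures are nonnegative and finitely supported. A measure is \emph{symmetric} if it is invariant under the 48 symmetries of the cube. Its \emph{energy} is
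\[
\|\mu\|_G^2=\sum_{x,y}\mu(x)\mu(y)\tau_G(x,y)=\E_G\sum_{\text{clusters }K}\mu(K)^2 .
\]
Thus $\tau$ is positive definite, $\|\cdot\|$ is a translation-invariant norm, and $\|\mu\|_G\le\|\mu\|$.

We use the FKG and BK inequalities, the fact that $\xi_p\to\infty$ as $p\uparrow p_c$, and the bounds
\begin{equation}\label{eq:basic}
\tau(x)\le\pi(|x|/3)^2,\qquad\tau(x)\le e^{-|x|/\xi_p},
\end{equation}
see \cite[Chapter 6]{Gri} for the second one. We also use \cite[Theorem 1.1]{Gla}: for independent bond percolation on a locally finite graph, with arbitrary edge probabilities,
\begin{equation}\label{eq:glad}
\PP[x\lr y\lr z]^2\le8\,\PP[x\lr y]\,\PP[y\lr z]\,\PP[x\lr z].
\end{equation}

In \S\S\ref{sec:cap}--\ref{sec:regular}, $n$ is a large integer. The letter $L$ denotes a quantity of the form $C(\log n)^C$ which may change at each occurrence. An event holds \emph{with overwhelming probability} if it fails with probability at most $Ce^{-c\log^2n}$. We may intersect polynomially many such events.

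The first lemma is a weighted form of Hutchcroft's theorem \cite[\S2]{Hut}, with essentially his proof.

\begin{lemma}\label{lem:tight}
For $\mu\ne0$ and $k\ge1$, $\ \PP_G[\mu(K)\ge4k\|\mu\|_G\text{ for some cluster }K]\le4^{-k}$.
\end{lemma}
\begin{proof}
Let $m=2\|\mu\|_G$. Atoms have mass at most $m/2$, and a cluster of mass at least $m$ exists with probability at most $1/4$. In a finite rooted tree of mass at least $m$, take a vertex $v$ furthest from the root whose subtree has mass at least $m$. Collect the subtrees of its children one at a time until, together with $v$, they have mass at least $m$. Deleting them and keeping $v$ removes mass less than $2m$. Hence a cluster of mass at least $2km$ contains $k$ edge-disjoint trees of mass at least $m$. Apply the BK inequality.
\end{proof}

\begin{lemma}\label{lem:square}
Let $h$ be a symmetric nonnegative kernel on a finite set $W$ with $h(x,x)=1$, and put $\|\mu\|_h^2=\sum\mu(x)\mu(y)h(x,y)$. Suppose that $f_t\ge0$ and $\mu(f_t)\le a_t\|\mu\|_h$ for all $t$ and all measures $\mu$ on $W$. Then for all $\mu$,
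\[
\mu\Big(\big(\textstyle\sum_tf_t^2\big)^{1/2}\Big)\le C\log^{3/2}(2|W|)\,\big(\textstyle\sum_ta_t^2\big)^{1/2}\|\mu\|_h .
\]
\end{lemma}
\begin{proof}
Let $g=(\sum f_t^2)^{1/2}$ and $A=(\sum a_t^2)^{1/2}$. Point masses give $f_t\le a_t$ and $g\le A$. Fix $\lambda>0$ with $\{g>\lambda\}\neq\emptyset$. Let $\nu$ minimise $\|\nu\|_h$ among probability measures on this set, and put $\mathcal E=\|\nu\|_h^2\in[1/|W|,1]$. By minimality, $\sum_yh(x,y)\nu(y)=\mathcal E$ on $\supp\nu$. Hence $\|\nu1_U\|_h^2\le\mathcal E\nu(U)$ for every $U$. Taking $U=\{f_t>u\}$ gives $\nu(f_t>u)\le\mathcal Ea_t^2/u^2$. We integrate against $2u\,du$ on $[0,a_t]$ and get $\nu(f_t^2)\le\mathcal Ea_t^2(1+\log|W|)$. Summing over $t$ gives $\lambda^2\le\mathcal EA^2(1+\log|W|)$.

Every $\mu$ satisfies $\|\mu\|_h\ge\sqrt{\mathcal E}\,\mu(g>\lambda)$. Therefore
\[
\mu(g>\lambda)\le\|\mu\|_h\min\big\{|W|^{1/2},\ A\sqrt{1+\log|W|}\,/\lambda\big\}.
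\]
Integrate over $\lambda\in[0,A]$.
\end{proof}

The last lemma combines the entropy inequalities of Kaimanovich--Vershik and Ruzsa, see \cite{Tao}, with a reflection. Here $H$ is the Shannon entropy.

\begin{lemma}\label{lem:entropy}
Let $X,Z$ be independent, bounded and $\Z^3$-valued, with $Z$ symmetric. Then
\[
H(X+Z)\ge\tfrac56H(Z)+\tfrac12H(|X|)-C.
\]
\end{lemma}
\begin{proof}
Condition on the face of $\partial\Lambda_{|X|}$ on which $X$ lies. On average this does not increase $H(X+Z)$, and it lowers $H(|X|)$ by at most $\log6$. So we may assume that $X_1=|X|$. Let $\Delta=H(X+Z)-H(Z)$, which is unchanged if a symmetry is applied to $X$.

Let $X^1,X^2,X^3$ be independent of each other and of $Z$, with $X^i$ distributed as $X$ with the coordinates $1$ and $i$ exchanged. Let $R_i$ change the sign of the $i$-th coordinate. Put $W=\sum X^i$ and $W'=\sum R_iX^i$. For independent variables, data processing gives $H(Z+Y+Y')-H(Z+Y')\le H(Z+Y)-H(Z)$. Hence $H(W+Z)$ and $H(W'+Z)$ are at most $H(Z)+3\Delta$. Since $Z$ is independent of $(W,W')$,
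\[
H(W-W')+H(Z)\le H(W+Z,W'+Z)\le2H(Z)+6\Delta .
\]
Finally $W-W'=2(X^1_1,X^2_2,X^3_3)$ has entropy $3H(|X|)$.
\end{proof}

\section{A capacity inequality}\label{sec:cap}

In this section and the next we fix $G\subset\Z^3$ and write $\PP$, $\tau$, $\|\cdot\|$ for $\PP_G$, $\tau_G$, $\|\cdot\|_G$. All bounds are uniform in $G$.

A \emph{search} from $O\subset G\cap\Lambda_n$ is a deterministic rule of the following kind. Put $S_0=O$. At step $t\ge1$, depending on the previous answers, the search stops or queries a new edge $e_t=u_tv_t$ with $u_t\in S_{t-1}$ and $v_t\in(G\cap\Lambda_n)\setminus S_{t-1}$. The answer is $\omega_t\in\{0,1\}$. If the edge is open then $v_t$ is \emph{found} and $S_t=S_{t-1}\cup\{v_t\}$; otherwise $S_t=S_{t-1}$. A search may ignore edges and may stop early. Let $\F_t$ be its filtration and let $t(x)$ be the time at which $x$ is found, with $t(x)=0$ on $O$.

\begin{lemma}\label{lem:mart}
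Let $Z_t=Z_{t-1}+(\omega_t-p)a_t$, where $a_t$ is $\F_{t-1}$-measurable.
\begin{enumerate}
\item[(i)] Fix $\lambda>0$. With overwhelming probability, $\sum_{i\le t}a_i^2\ge\lambda^2/\log^2n$ for every $t$ such that $|Z_t-Z_0|\ge\lambda$.
\item[(ii)] If $Z$ is positive then, with overwhelming probability, for every $t$,
\[
\sum_{i\le t}(a_i/Z_{i-1})^2\le C\big(\log^2n+\log(Z_0/Z_t)\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Hoeffding's lemma $\exp(uZ_t-\frac{u^2}8\sum_{i\le t}a_i^2)$ is a supermartingale for all real $u$, which gives (i). In (ii), positivity forces $|a_t|\le CZ_{t-1}$. Since $\sqrt{1+y}\le1+y/2-cy^2$ on $[-1,C]$, the process $\sqrt{Z_t}\exp(c\sum_{i\le t}(a_i/Z_{i-1})^2)$ is a supermartingale. Apply the maximal inequality.
\end{proof}

For a family $\mathcal B$ of subsets of $G$ and $t\ge1$, define
\[
\kappa_t(\mathcal B)=\PP[\C_{v_t}\in\mathcal B,\ \C_{v_t}\cap O=\emptyset\mid\F_{t-1},\ e_t\text{ closed}].
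\]
Let $\kappa_0(\mathcal B)$ be the expected number of clusters in $\mathcal B$ which meet $O$. We view $\kappa_t$ as a measure on sets $K$ and write, for instance, $\kappa_t[x,b\in K]$.

Suppose that all members of $\mathcal B$ contain $x$, and let $Y_t=\PP[\C_x\in\mathcal B,\ \C_x\cap O=\emptyset\mid\F_t]$. Opening $e_t$ never creates this event, and destroys it exactly when $v_t\in\C_x$. Thus
\[
Y_0=\PP[\C_x\in\mathcal B]-\kappa_0(\mathcal B),\qquad Y_t-Y_{t-1}=-(\omega_t-p)\kappa_t(\mathcal B).
\]
If $x$ is found then $Y_{t(x)}=0$. By Lemma \ref{lem:mart}(i), with overwhelming probability,
\begin{equation}\label{eq:screen}
x\text{ is found}\quad\Longrightarrow\quad\PP[\C_x\in\mathcal B]\le L\Big(\sum_{t=0}^{t(x)}\kappa_t(\mathcal B)^2\Big)^{1/2}.
\end{equation}
The same computation shows that $M_t(b)=\PP[b\lr O\mid\F_t]$ starts at $\kappa_0[b\in K]$ and has increments $(\omega_t-p)\kappa_t[b\in K]$.

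A cluster which avoids $O$ contains no queried open edge, so it is a connected set in fresh percolation. Let $\mu$ be a measure on $G\cap\Lambda_n$, and note that $\mu(G)\le|\Lambda_n|^{1/2}\|\mu\|$. Lemma \ref{lem:tight} with $k=\lceil\log^2n\rceil$ gives, for all $t\ge0$ and all $\mathcal B$,
\begin{equation}\label{eq:mass}
\int_{\mathcal B}\mu(K)\,d\kappa_t\le\big(L\kappa_t(\mathcal B)+n^{-100}\big)\|\mu\| .
\end{equation}
This bound is deterministic.

\begin{proposition}\label{prop:cap}
Fix a search and $b\in G$. With overwhelming probability, for every $T$ and every measure $\mu$ on $S_T$,
\[
\sum_x\mu(x)\tau(x,b)\le L\Big(n^{-150}+\sum_{t=0}^T\kappa_t[b\in K]^2\Big)^{1/2}\|\mu\| .
\]
\end{proposition}
\begin{proof}Let $f_t(x)=\kappa_t[x,b\in K]$. By \eqref{eq:screen}, $\tau(x,b)\le L(\sum_{t\le T}f_t(x)^2)^{1/2}$ on $S_T$. By \eqref{eq:mass}, Lemma \ref{lem:square} applies with $a_t=L\kappa_t[b\in K]+n^{-100}$. There are at most $Cn^3$ steps.
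\end{proof}

\section{Gluing without sprinkling}\label{sec:glue}

\subsection{Layered searches}

Fix an interval of integers $J=[a,a+r]\subset[0,n]$. The \emph{level} of $x$ is the point of $J$ closest to $|x|$. A search from $O$ is \emph{layered} if there are $\F_t$-measurable sets $O_t\subset S_t$, with $O_0=O$, such that
\begin{itemize}
\item $O_t$ meets at most $10\log n$ levels;
\item $O_t$ contains the vertex found at step $t$, if any, and every $u_{t'}$ with $t'>t$ that lies in $S_t$.
\end{itemize}
So, at any time, the search will only continue from a few levels. A search which is layered for $J$ is layered for every subinterval of $J$.

\begin{lemma}\label{lem:layer}
Let $O\subset W\subset G\cap\Lambda_n$, with $O$ inside one level. Some layered search from $O$ queries only edges of $W$ and finds all vertices connected to $O$ in $W$.
\end{lemma}
\begin{proof}
Call a found vertex \emph{pending} if an unqueried edge joins it to a vertex of $W$ not yet found. For a dyadic interval $I$ of integers we define a procedure $P(I)$, which ends when no pending vertex has its level in $I$. If $I$ is a single level, $P(I)$ queries such edges from pending vertices of that level. Otherwise it calls $P$ on the two halves of $I$ alternately. Run $P$ on the smallest dyadic interval containing $[0,n]$.

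Let $v\notin O$ be pending or just found, and say that it was found from $u$. Let $I$ be the smallest dyadic interval containing the levels of $u$ and $v$. The call to $P(I)$ during which $v$ was found has not ended. The two levels differ by at most one, so the level of $v$ is either the only point of $I$ or one of its two middle points. At most $2+\log_2(n+1)$ calls are in progress at any time, and the lemma follows.
\end{proof}

The \emph{radial search} from $\Lambda_a$ applies this procedure to $W=\Lambda_j$ for $j=a+1,a+2,\dotsc$ in turn; we call these the \emph{stages}. After stage $j$ it has found the set $\C^j$ of vertices connected to $\Lambda_a$ in $\Lambda_j$, and we put $\C^a=\Lambda_a$. Each stage starts with its pending vertices in one level. Hence the radial search is layered, once we add to $O_t$ the found vertices of $\partial\Lambda_j$ during stage $j$.

\subsection{The gluing inequality}

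Run two searches on the same configuration, from $O$ and from $A$. The notation $S_t,\F_t,t(y),O_t$ refers to the first. Let $S'(y)$ be the set found by the second when it finds $y$. We call $y$ a \emph{contact} if both searches find $y$ and $S_{t(y)}\cap S'(y)=\{y\}$. This notion is symmetric in the two searches. With $\max\emptyset=0$, put
\[
\Sigma_b=\sum_{j\in J}\max\{\tau(y,b):y\text{ is a contact of level }j\}.
\]

\begin{theorem}\label{thm:glue}
For any two layered searches and any $b\in G\cap\Lambda_n$,
\[
\E\Sigma_b\le L\,\Pi(r)\big(\PP[O\lr b]+n^{-20}\big).
\]
\end{theorem}

\begin{proof}
Let $\K$ be the smallest constant which can replace $L\Pi(r)$, for all pairs of layered searches and all $b$. There are finitely many of these, so $\K$ is finite and attained. We may assume that $\K\ge2$.

\medskip\noindent\emph{Reversal.} Take any pair of layered searches and a history of the first one up to time $t$. Call $y$ a \emph{contact after $t$} if it is found by both searches, if $y\in O_t$ or $t(y)>t$, and if $S_{\max(t,t(y))}\cap S'(y)=\{y\}$. Every contact with $t(y)\ge t$ is a contact after $t$. We claim that for $x\in G\cap\Lambda_n$,
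\begin{equation}\label{eq:rev}
\E\Big[\sum_{j\in J}\max\{\tau(y,x):y\text{ is a contact after $t$ of level }j\}\Bigm|\F_t\Big]\le\K\big(\PP[A\lr x]+n^{-20}\big).
\end{equation}
The continuation of the first search is a layered search from $O_t$. Modify the second search by answering ``closed'', without looking, whenever it asks for one of $e_1,\dots,e_t$. This is a layered search from $A$. Both new searches query only edges which are independent of the history.

Let $y$ be a contact after $t$. Until it finds $y$, the original second search queries only edges with an endpoint outside $S_t$. Those among $e_1,\dots,e_t$ are closed, so the modification has no effect up to that time. Hence $y$ is a contact of the two new searches. The definition of $\K$, with the search from $A$ in the first role, gives \eqref{eq:rev}.

\medskip\noindent\emph{Truncation.} Now take a pair and a vertex $b$ which attain $\K$, and write $M_t=M_t(b)$. Since $\Sigma_b\le n+1$ and $\E\Sigma_b\ge2n^{-20}$, there is a dyadic $\sigma$ such that $E=\{\sigma<\Sigma_b\le2\sigma\}$ satisfies
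\begin{equation}\label{eq:level}
\sigma\PP[E]\ge\K(M_0+n^{-20})/L.
\end{equation}
Let $\lambda=2M_0/\PP[E]$ and $E'=E\cap\{\max_tM_t<\lambda\}$. Then $\PP[E']\ge\PP[E]/2$. Let $T$ be the first time at which $M_t\ge\lambda$, or the end of the search if there is none. Since $M_t\le M_{t-1}/p$, we have $M_T\le\lambda/p$. Therefore
\begin{equation}\label{eq:Q}
\E\sum_{t=0}^T\kappa_t[b\in K]^2\le C\,\E M_T^2\le C\lambda M_0=CM_0^2/\PP[E].
\end{equation}

\medskip\noindent\emph{A measure of small energy.} In each level which has a contact, \emph{select} one that maximises $\tau(y,b)$. For $x$ found by the first search let
\[
w(x)=\PP[E',\ x\text{ is selected}\mid\F_{t(x)}],
\]
and let $w(x)=0$ otherwise. Then $w$ is supported on $S_T$, and for every deterministic $f$,
\begin{equation}\label{eq:proj}
\E\sum_xw(x)f(x)=\E\Big[1_{E'}\sum_{x\text{ selected}}f(x)\Big].
\end{equation}
The variable $w(x)1\{t(x)\le t(y)\}$ is $\F_{t(y)}$-measurable. Using this, and then \eqref{eq:rev} at time $t(x)$, we get
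\[
\E\|w\|^2\le2\,\E\sum_xw(x)\!\!\sum_{\substack{y\text{ selected}\\ t(y)\ge t(x)}}\!\!\tau(x,y)\le2\K\,\E\sum_xw(x)\big(\PP[A\lr x]+n^{-20}\big).
\]
If $x$ has level $j$ then $\PP[A\lr x]\le\sum_i\pi(|i-j|)$, where $i$ runs over the at most $10\log n$ levels met by $A$. At most one vertex is selected in each level, so \eqref{eq:proj} gives
\begin{equation}\label{eq:en}
\E\|w\|^2\le L\K\,\Pi(r)\,\PP[E].
\end{equation}

\medskip\noindent\emph{Conclusion.} Apply Proposition \ref{prop:cap} to $w$ and take expectations. The exceptional event contributes at most $n^{-20}$. By \eqref{eq:proj}, the Cauchy--Schwarz inequality, \eqref{eq:Q} and \eqref{eq:en},
\[
\tfrac12\sigma\PP[E]\le\E\sum_xw(x)\tau(x,b)\le L(M_0+n^{-20})\sqrt{\K\,\Pi(r)}.
\]
Comparing with \eqref{eq:level} gives $\K\le L\sqrt{\K\,\Pi(r)}$, which is the theorem.
\end{proof}

Contacts will always be produced as follows. Run the radial search together with a search given by Lemma \ref{lem:layer} which starts outside $\Lambda_j$. If the latter meets $\C^j$, let $x_j$ be the first vertex of $\C^j$ that it finds. This vertex is entered through an open edge from outside $\C^j$, so $x_j\in\partial\Lambda_j$. It is a contact, because the radial search has not left $\C^j$ when it finds $x_j$.

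\begin{corollary}\label{cor:glue}
\emph{(a)} For each $m\ge1$ there is a symmetric random vector $X_m$, with $|X_m|$ uniform on $\{0,\dots,m-1\}$ and with law not depending on $G$, such that if $\Lambda_m\subset G\cap\Lambda_n$ and $b\in G\cap\Lambda_n$ then
\[
\E\,\tau_G(X_m,b)\le\frac{L\,\Pi(m)}{m\pi(m)}\big(\tau_G(0,b)+n^{-20}\big).
\]
\emph{(b)} If $\Lambda_{3m}\subset G\subset\Lambda_n$ and $O\subset G\setminus\Lambda_{2m-1}$ then
\[
\PP_G[O\lr\Lambda_m]\le\frac{L\,\Pi(m)}{m\chi(m)}\sum_{b\in\Lambda_{3m}}\PP_G[O\lr b]+n^{-16}.
\]
\end{corollary}
\begin{proof}
(a) Take $J=[0,m]$, the radial search from $0$ and a search from $\partial\Lambda_m$ in $\Lambda_m$. Given $0\lr\partial\Lambda_m$, let $X_m=x_j$ for a uniform $j<m$, and apply the theorem. Average over the images of the two searches under the symmetries.

(b) Take $J=[m,2m]$, a search from $O$ in $G$ and the radial search from $\Lambda_m$. If $O\lr\Lambda_m$ then $x_j$ exists for $m\le j<2m$, and $\sum_{b\in\Lambda_{3m}}\tau_G(x_j,b)\ge\chi(m)$. Sum the theorem over $b$.
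\end{proof}

\section{A measure on every large cluster}\label{sec:measure}

From here on $\tau$ and $\|\cdot\|$ refer to $\Z^3$ again. Let $\|\mu\|_{(r)}^2$ be the sum of $\mu(x)\mu(y)\tau(x,y)$ over the pairs with $\big||x|-|y|\big|\le r$.

\begin{proposition}\label{prop:measure}
Let $\log^2n\le\ell\le n$ and $m=\lfloor\ell/\log^2n\rfloor$, and consider the radial search from $0$. With overwhelming probability, if $0\lr\partial\Lambda_\ell$ then there is a probability measure $\mu$ on $\bigcup_{j<\ell}(\C^j\cap\partial\Lambda_j)$ such that, for all $j$ and all $r\ge1$,
\[
\mu(\partial\Lambda_j)\le\frac4m,\qquad\|\mu\|^2\le\frac{L\,\Pi(m)^2}{m^2},\qquad\|\mu\|_{(r)}^2\le\frac{L\,\Pi(r)\Pi(m)}{m^2}.
\]
\end{proposition}
\begin{proof}
Let $\mathcal G_j$ be the $\sigma$-field at the end of stage $j$. Fix a window $[a,a+m)$ with $a+m\le\ell$. Define $x_j$ using a search from $A=\partial\Lambda_{a+m}$ in $\Lambda_{a+m}$. We take both searches layered for $[0,n]$. For $j$ in the window and $x\in\C^j\cap\partial\Lambda_j$, put $w(x)=\PP[x_j=x\mid\mathcal G_j]$. Then
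\[
w(\partial\Lambda_j)=U_j:=\PP[0\lr A\mid\mathcal G_j].
\]
For $j'\ge j$, the vertex $x_{j'}$ is a contact after the end of stage $j$. Apply \eqref{eq:rev} with $J=[j,\min(j+r,a+m)]$, where we now know that $\K\le L\Pi(r)$. For $x\in\partial\Lambda_j$ this gives
\[
\E\Big[\sum_{j\le|y|\le j+r}w(y)\tau(x,y)\Bigm|\mathcal G_j\Big]\le L\,\Pi(r)\big(\pi(a+m-j)+n^{-20}\big).
\]
Hence $\E[\|w\|_{(r)}^2\mid\mathcal G_a]\le L\Pi(r)\Pi(m)$. We use Markov's inequality for dyadic $r\le2m$, together with $\Pi(2r)\le2\Pi(r)$ and $\|w\|=\|w\|_{(m)}$. With conditional probability at least $5/6$, we get $\|w\|_{(r)}^2\le L\Pi(r)\Pi(m)$ for all $r$.

The total mass of $w$ is at most $m$ and has conditional mean $mU_a$. If $U_a\ge1/2$, it is at least $m/4$ with conditional probability at least $1/3$. So with conditional probability at least $1/6$, normalising $w$ gives the required $\mu$. If $U_a<1/2$, the cluster fails to reach $A$ with conditional probability at least $1/2$. In both cases, given $\mathcal G_a$, the cluster reaches $A$ without this window producing $\mu$ with probability at most $5/6$. This event is $\mathcal G_{a+m}$-measurable, and we iterate over $\lfloor\log^2n\rfloor$ consecutive windows.
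\end{proof}

\section{Regular scales}\label{sec:regular}

Let $\eps\in(0,1)$. We say that $s\ge1$ is \emph{$\eps$-regular} if $r^{1-\eps}\pi(r)\le s^{1-\eps}\pi(s)$ for all $1\le r\le s$.

\begin{proposition}\label{prop:regular}
There is $c_\eps>0$ such that $\chi(s^{1+\eps})\ge c_\eps s^{3-\eps}\pi(s)^2$ for all $p$ and all $\eps$-regular $s$.
\end{proposition}

For the proof, fix $\eps$ and a sequence of pairs $(p,s)$ such that $s\to\infty$ and $s$ is $\eps$-regular for $p$. All objects below depend on the term of the sequence. We write $a\lle b$ if $a\le s^{o(1)}b$, where the $o(1)$ is deterministic and does not depend on any vertex or measure involved. Put $\pi=\pi(s)$ and $n=s^2$, so that $L\lle1$. Regularity gives
\begin{equation}\label{eq:reg}
\pi\ge c/s,\qquad\pi(r)\le(s/r)\pi,\qquad\Pi(r)\le C_\eps(r/s)^\eps s\pi\qquad(1\le r\le s).
\end{equation}
By \eqref{eq:basic}, $\tau(z)\lle\pi^2$ whenever $|z|\gge s$.

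Call a symmetric probability measure $\alpha$ \emph{$\theta$-admissible} if $\|\alpha\|\lle\pi$ and there is $R\lle s$ such that every $z\in\supp\alpha$ satisfies
\[
\tau_{\Lambda_R}(0,z)\gge\pi^2,\qquad|z|\gge s,\qquad\alpha(z)\lle s^{-\theta}.
\]
In that case $\chi(R)\gge s^\theta\pi^2$. Since the sequence is arbitrary, the proposition follows if we construct a $\theta$-admissible measure for every $\theta<3$.

\subsection{A thin cluster}

Let $\ell\le s\le R$ with $\ell\gge s$ and $R\lle s$. We run the radial search from $0$ up to stage $\ell$, for percolation in a box $G$ to be chosen. Put $v_0=0$, and count step $0$ as stage $0$. At step $t$ call $K$ \emph{large} if it meets $\partial\Lambda_\ell(v_t)$, and let $q_t=\kappa_t[K\text{ large}]$. We need an outcome for which $\sum q_t^2$ is small. We obtain it by making the cluster of $0$ as thin as a large cluster can reasonably be.

\begin{lemma}\label{lem:thin}
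There is a box $G=\Lambda_{R'}$, with $R+\ell\le R'\lle s$, such that with probability at least $\exp(-C\log^{3/2}s)$ we have both $0\lr\partial\Lambda_\ell$ and $\sum_tq_t^2\lle1$.
\end{lemma}
\begin{proof}
Let $I=\lfloor\sqrt{\log s}\rfloor$. For $0\le i\le I$ put $R_i=R+(I+1-i)\ell$ and $P_i=s^{-2-100i}$. Let $V_i$ be the least $V$ such that
\[
\PP_{\Lambda_{R_i}}[0\lr\partial\Lambda_\ell,\ |\C_0|\le V]\ge P_i .
\]
Then $1\le V_i\le s^4$, so some $i<I$ has $V_{i+1}\ge s^{-4/I}V_i$. Take $G=\Lambda_{R_i}$, and let $E$ be the event above with $V=V_i$.

Suppose that the cluster in $G$ of a vertex $v\in\Lambda_\ell$ meets $\partial\Lambda_\ell(v)$ and has fewer than $V_{i+1}$ vertices. Then so does its cluster in $\Lambda_{R_{i+1}}(v)$, and this has probability less than $P_{i+1}$. Each edge is queried at most once, so
\[
\E\sum_{t\ge1}\kappa_t[K\text{ large},\ |K|<V_{i+1}]\le Cs^3P_{i+1}.
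\]
Hence the sum is at most $1$, except with probability $P_i/4$.

For the other clusters consider $N_t=\E[e^{-|\C_0|/V_i}\mid\F_t]$, with increments $(\omega_t-p)a_t$. Condition on $e_t$ being closed and on $\C_{v_t}=K\not\ni0$. This makes $\C_0$ stochastically smaller, and opening $e_t$ then adds $K$ to it. Therefore
\[
|a_t|/N_{t-1}\ge\int(1-e^{-|K|/V_i})\,d\kappa_t\ge cs^{-4/I}\kappa_t[|K|\ge V_{i+1}].
\]
At the final time $T$ we have $\PP[E,\,N_T\le P_i/20]\le e\,\E[N_T;\,N_T\le P_i/20]\le P_i/4$. If $N_T>P_i/20$, Lemma \ref{lem:mart}(ii) gives $\sum_t\kappa_t[|K|\ge V_{i+1}]^2\lle1$ with overwhelming probability. Since $q_0\le1$, the conclusion holds with probability at least $P_i/4$.
\end{proof}

The probability in the lemma is much larger than $e^{-c\log^2n}$. So we may fix an outcome on which its conclusion holds, together with that of Proposition \ref{prop:measure} and the polynomially many instances of \eqref{eq:screen} and Lemma \ref{lem:mart} used below. By \eqref{eq:reg}, the measure $\mu$ of Proposition \ref{prop:measure} satisfies
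\begin{equation}\label{eq:mu}
\mu(\partial\Lambda_j)\lle1/s,\qquad\|\mu\|\lle\pi,\qquad\|\mu\|_{(r)}^2\lle(r/s)^\eps\pi^2\quad\text{uniformly in }1\le r\le s.
\end{equation}
The uniformity in $r$ is important. Given any factor $s^{-o(1)}$, we can choose $r\gge s$ so that $\|\mu\|_{(r)}/\pi$ is smaller than this factor.

Define $g(x)=(\sum_t\kappa_t[x\in K,\ K\text{ large}]^2)^{1/2}$. By \eqref{eq:mass} and Lemma \ref{lem:square},
\begin{equation}\label{eq:g}
\nu(g)\lle\|\nu\|_G\qquad\text{for every measure $\nu$ on }G.
\end{equation}

\begin{lemma}\label{lem:extract}
Let $\alpha$ be a probability measure on $\Lambda_R$. Suppose that $\nu\le\mu*\alpha$ has atoms at most $s^{-\theta}$ and that $\|\nu\|_G\gge\pi$. Then a $\theta$-admissible measure exists.
\end{lemma}
\begin{proof}
The function $F(z)=\prod_i(1-|z_i|/2r)_+$ is positive definite, is supported on $\Lambda_{2r}$, and is at least $1/8$ on $\Lambda_r$. So $\tau F$ has a nonnegative Fourier transform. As $|\hat\alpha|\le1$,
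\[
\sum_{|b-b'|\le r}\nu(b)\nu(b')\tau_G(b,b')\le8\sum_{b,b'}(\mu*\alpha)(b)\,(\mu*\alpha)(b')\,(\tau F)(b-b')\le8\|\mu\|_{(2r)}^2 .
\]
By \eqref{eq:mu} we can choose $r\gge s$ so that this is at most $\frac14\|\nu\|_G^2$. The pairs with $|b-b'|>r$ and $\tau_G(b,b')>\frac14\|\nu\|_G^2$ then contribute at least half of $\|\nu\|_G^2$. Each of them has $\tau_G(b,b')\lle\pi^2$, so their $\nu\otimes\nu$-mass is $\gge1$.

Restrict $\nu\otimes\nu$ to these pairs, normalise it, and let $\alpha'$ be the symmetrised law of $b-b'$. Its atoms are $\lle s^{-\theta}$. On its support, $|z|>r$ and $\tau_{\Lambda_{2R'}}(0,z)\gge\pi^2$. Finally $\|\alpha'\|\lle\|\nu\|\le\|\mu\|\lle\pi$ by the triangle inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:regular}}

\noindent\emph{A $0$-admissible measure.} Take $\ell=\lfloor s/3\rfloor$ and $R=s$. For $x\in\supp\mu$, apply \eqref{eq:screen} to the family of sets which contain $x$ and are not contained in $\Lambda_{2\ell}(x)$. A cluster in this family which contains $v_t$ is large. We get $\pi\le\pi(2\ell+1)\le Lg(x)$. By \eqref{eq:g}, $\|\mu\|_G\gge\pi$. Apply Lemma \ref{lem:extract} with $\nu=\mu$ and $\alpha$ the point mass at $0$.

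\medskip
Now let $\alpha$ be $\theta$-admissible, with $\theta<3$ and with radius $R\ge s$. We construct a $\theta'$-admissible measure for any fixed $\theta'<\frac56\theta+\frac12$. This suffices, since the iterates of $\theta\mapsto\frac56\theta+\frac12$ converge to $3$. Make a new choice of $G$, of the outcome and of $\mu$, with this $R$ and with
\[
\ell=\big\lfloor\tfrac14\min\big(s,\ \min\{|z|:z\in\supp\alpha\}\big)\big\rfloor .
\]
For $x\in\supp\mu$ and $z\in\supp\alpha$ we have $\tau_G(x,x+z)\gge\pi^2$, and a cluster containing $v_t$ and $x+z$ is large. By \eqref{eq:screen},
\begin{equation}\label{eq:total}
\Big(\sum_{t\le t(x)}\kappa_t[x,x+z\in K]^2\Big)^{1/2}\gge\pi^2 .
\end{equation}

\noindent\emph{Most of this sum is collected far from $x$.} Recall that $x$ is found in stage $|x|$. Call a step $t\le t(x)$ \emph{late} for $x$ if its stage exceeds $|x|-r$, and \emph{early} otherwise. Let $A(x,z)$ and $g_{\rm late}(x)$ be defined like the left side of \eqref{eq:total} and like $g(x)$, using only the steps late for $x$.

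Fix $x$. For any measure $\beta$ on $\supp\alpha$, \eqref{eq:mass} applied to a translate of $\beta$ gives
\[
\sum_z\beta(z)\kappa_t[x,x+z\in K]\le\big(L\kappa_t[x\in K,\ K\text{ large}]+n^{-100}\big)\|\beta\| .
\]
By Lemma \ref{lem:square}, $\sum_z\alpha(z)A(x,z)\lle\pi\,(g_{\rm late}(x)+n^{-90})$.

Next, a step of stage $j$ is late only for vertices with $j\le|x|<j+r$. The restriction of any measure $\beta$ to these vertices has norm at most $\|\beta\|_{(r)}$. So \eqref{eq:mass} and Lemma \ref{lem:square}, now with the kernel of $\|\cdot\|_{(r)}$, give $\mu(g_{\rm late})\lle\|\mu\|_{(r)}$. Altogether,
\[
\sum_{x,z}\mu(x)\alpha(z)A(x,z)\lle(r/s)^{\eps/2}\pi^2\qquad\text{uniformly in }r.
\]
By Markov's inequality we can choose $r\gge s$ so that, for a set of pairs $(x,z)$ of $\mu\otimes\alpha$-mass $1-o(1)$, \eqref{eq:total} holds with the sum restricted to early steps.

\medskip\noindent\emph{For such a pair, $g(x+z)\gge\pi$.} Put $b=x+z$ and $Z_t=\PP_G[x,b\in\C_0\mid\F_t]$. Then $Z_0=\kappa_0[x,b\in K]$, and the increments of $Z$ are $(\omega_t-p)a_t$ with $a_t\ge\kappa_t[x,b\in K]$. Lemma \ref{lem:mart}(ii), applied to $Z+n^{-20}$, gives for every $t$
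\[
\Big(\sum_{i=0}^t\kappa_i[x,b\in K]^2\Big)^{1/2}\le L\big(\max_{i\le t}Z_i+n^{-20}\big).
\]
So $Z_t\gge\pi^2$ at some early step $t$. At that time no edge of $\Lambda_{r-1}(x)$ has been queried, and thus $\PP_G[0\lr x\mid\F_t]\le\pi(r-1)\lle\pi$. A connection from $x$ to $b$ outside $\C_0$ uses only unqueried edges, so
\[
\PP_G[x\lr b\mid\F_t]\le\tau(z)+Z_t\lle Z_t .
\]
Inequality \eqref{eq:glad}, for the conditional measure, now reads $Z_t^2\lle\pi\,Z_t\,M_t(b)$. Hence $M_t(b)\gge\pi$. By Lemma \ref{lem:mart}(i), used for dyadic $\lambda\in[n^{-20},1]$, we conclude that $g(b)=(\sum_t\kappa_t[b\in K]^2)^{1/2}\gge\pi$.

\medskip\noindent\emph{Entropy.} We have shown that $g\gge\pi$ on a set of $\mu*\alpha$-mass $1-o(1)$. By Lemma \ref{lem:entropy} and \eqref{eq:mu}, the entropy of $\mu*\alpha$ is at least $(\frac56\theta+\frac12-o(1))\log s$. Its support has at most $s^{3+o(1)}$ points. Therefore the atoms of size at most $s^{-\theta'}$ carry a mass bounded away from $0$. Let $\nu$ be the restriction of $\mu*\alpha$ to those of them which lie in the set above. By \eqref{eq:g}, $\|\nu\|_G\gge\nu(g)\gge\pi$. Lemma \ref{lem:extract} gives a $\theta'$-admissible measure.\qed

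\section{From regular scales to all scales}\label{sec:all}

In the rest of the paper $n\le\xi_p$, and $a\lle b$ means that $a\le n^{o(1)}b$ as $n\to\infty$, uniformly in $p$. Corollary \ref{cor:glue} will be used after translations and with $n$ replaced by $Cn$.

\subsection{The averaged two-point function}

We start with a classical consequence of the BK inequality. For $1\le r\le R/3$, choose $Y_R\subset\partial\Lambda_R$ to be a maximal set of points at mutual distance at least $r$. Then $|Y_R|\le C(R/r)^2$, and the boxes $\Lambda_r(y)$, $y\in Y_R$, cover $\partial\Lambda_R$.

\begin{lemma}\label{lem:crit}
If $R\le6\xi_p$ then $\sum_{y\in Y_R}\PP_{\Lambda_R}[\Lambda_r\lr\Lambda_r(y)]\ge e^{-6}$ and $\PP[\Lambda_r\lr\partial\Lambda_{R/3}]\ge cr/R$.
\end{lemma}
\begin{proof}
Call the sum $\sigma$. Cutting a path at its first visit to $\partial\Lambda_R$ gives $\PP[\Lambda_r\lr\partial\Lambda_t]\le\sigma\PP[\Lambda_r\lr\partial\Lambda_{t-R}]$ for $t\ge R+r$. Thus $\pi(kR+r)\le\sigma^k$ for all $k$, and $\sigma\ge e^{-R/\xi_p}$. Each term of the sum is at most $\PP[\Lambda_r\lr\partial\Lambda_{R/3}]^2$, which gives the second bound.
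\end{proof}

\begin{proposition}\label{prop:all}
For $n\le\xi_p$ we have $\max_{r\le n}r\pi(r)\lle n\pi(n)$ and $\chi(n)\gge n^3\pi(n)^2$.
\end{proposition}
\begin{proof}
Fix a small $\eps$ and write $a\lesssim b$ for $a\le C_\eps n^{C\eps}b$. Let $s$ maximise $r^{1-\eps}\pi(r)$ over $1\le r\le n^{1-2\eps}$, and let $m=\lfloor s^{1+\eps}\rfloor\le n^{1-\eps}$. Then $s$ is $\eps$-regular, and
\begin{equation}\label{eq:max}
r\pi(r)\lesssim s\pi(s)\qquad(r\le n).
\end{equation}
So $\Pi(m)\lesssim m\pi(s)$, while $\chi(m)\gtrsim m^3\pi(s)^2$ by Proposition \ref{prop:regular}. With $G=\Lambda_{2n}$, Corollary \ref{cor:glue}(b) becomes
\begin{equation}\label{eq:G}
\PP_G[O\lr\Lambda_m(y)]\lesssim\frac1{m^3\pi(s)}\sum_{b\in\Lambda_{3m}(y)}\PP_G[O\lr b]+n^{-16}
\end{equation}
for $y\in\Lambda_n$ and $O\subset G\setminus\Lambda_{2m}(y)$.

Take $y=0$ and $O=\partial\Lambda_{2n}$. By Lemma \ref{lem:crit} we get $m/n\lesssim\pi(n)/\pi(s)$. Together with \eqref{eq:max}, this gives $\max_{r\le n}r\pi(r)\lesssim n\pi(n)$.

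Next let $n/2\le|y|\le n$. Apply \eqref{eq:G} around $0$ with $O=\Lambda_m(y)$, and then around $y$ with $O$ a single vertex:
\[
\PP_G[\Lambda_m\lr\Lambda_m(y)]\lesssim\frac1{m^6\pi(s)^2}\sum_{b\in\Lambda_{3m}}\ \sum_{b'\in\Lambda_{3m}(y)}\tau_G(b,b')+n^{-14}.
\]
Sum over $y\in Y_R$, defined with $r=m$, and over the multiples $R$ of $m$ in $[n/2,n]$. The boxes $\Lambda_{3m}(y)$ have bounded overlap, so Lemma \ref{lem:crit} gives $n/m\lesssim\chi(3n)/(m^3\pi(s)^2)$. By \eqref{eq:max},
\[
\chi(3n)\gtrsim n\,(s\pi(s))^2\gtrsim n^3\pi(n)^2 .
\]
Replace $n$ by $n/3$ in this bound, and let $\eps\to0$.
\end{proof}

With \eqref{eq:basic}, the proposition gives $\Pi(n)\lle n\pi(n)$, $\pi(n)\gge1/n$ and, uniformly in $r\ge1$,
\begin{equation}\label{eq:upper}
\sum_{|x|\le r}\tau(x)\lle r\max(r,n)^2\pi(n)^2 .
\end{equation}

\subsection{A Harnack inequality}

\begin{lemma}\label{lem:harnack}
Fix $a\in(0,1]$ and let $m=\lfloor an\rfloor$. Let $\Lambda_{101m}(w)\subset G\subset\Lambda_{Cn}$, $b\in G$ and $f=\tau_G(\cdot,b)+n^{-10}$. Suppose that $f\ge h>0$ on a set $U\subset\Lambda_m(w)$ with $|U|\gge n^3$. Then $f\gge h$ on all of $\Lambda_{2m}(w)$.
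\end{lemma}
\begin{proof}
We may take $w=0$. For fixed $k\ge1$ and $r=\lfloor m/k\rfloor$, Corollary \ref{cor:glue}(a) and Proposition \ref{prop:all} give
\begin{equation}\label{eq:super}
\E f(u+X_r)\lle f(u)\qquad(u\in\Lambda_{100m}).
\end{equation}
We first show that $f$ is rarely small. For $z\in\Lambda_m$ put
\[
\Phi(z)=m^{-3}\sum_{\sigma}\sum_{u\in\Lambda_{100m}}\frac{f(u+\sigma z)}{f(u)},
\]
where $\sigma$ runs over the symmetries of the cube. By \eqref{eq:super}, $\E\Phi(X_m)\lle1$. Call $z$ \emph{good} if $\Phi(z)\le10\,\E\Phi(X_m)+C$. The set of good vectors is symmetric. For a suitable $C$ it contains $0$ and, by FKG, the unit vectors.

Since $|X_m|$ is uniform, for at least nine tenths of the $j\in\{0,\dots,m-1\}$ there is a good vector $(j,z_2,z_3)$. Then $(j,-z_2,-z_3)$ is good too, and their sum is $(2j,0,0)$. Every integer of absolute value at most $m/2$ is a difference of two such $j$. Hence every $z\in\Lambda_{4m}$ is a sum of $64$ good vectors: at most $20$ and one unit vector for each coordinate. By H\"older's inequality,
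\[
\sum_{u\in\Lambda_{3m}}\Big(\frac{f(u+z)}{f(u)}\Big)^{1/64}\lle n^3\qquad(z\in\Lambda_{4m}).
\]
Fix $\eps>0$ and let $B=\{u\in\Lambda_{3m}:f(u)\le n^{-\eps}h\}$. Summing over $z$ gives $|B|\,|U|\,n^{\eps/64}\lle n^6$. So $|B|\lle n^{3-\eps/64}$.

Now fix $k$ with $3(5/6)^k<\eps/128$, and let $Z$ be the sum of $k$ independent copies of $X_r$, where $r=\lfloor m/k\rfloor$. Iterating Lemma \ref{lem:entropy} gives $H(Z)\ge(3-\eps/128)\log n-O(1)$. For $x\in\Lambda_{2m}$, the variable $x+Z$ takes its values in $\Lambda_{3m}$. Its entropy therefore forces $\PP[x+Z\notin B]\ge1/3$ for large $n$. Applying \eqref{eq:super} $k$ times, $f(x)\gge\E f(x+Z)\ge n^{-\eps}h/3$. Let $\eps\to0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:cross}, \ref{thm:rel} and \ref{thm:xi}}\label{sec:proofs}

We keep $p\in[p_c/2,p_c]$ and $n\le\xi_p$, so that the first sentence of Theorem \ref{thm:xi} is proved along the way. Write $\pi=\pi(n)$.

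\begin{proof}[Proof of Theorem \ref{thm:cross}]
We may assume that $D$ is bounded. For $a>0$ small enough and $m=\lfloor an\rfloor$, any $x,y\in nD'\cap\Z^3$ are joined by a chain $y=w_0,\dots,w_k=x$ of bounded length, with $|w_{i+1}-w_i|\le m$ and $\Lambda_{101m}(w_i)\subset G:=nD\cap\Z^3$.

By Proposition \ref{prop:all}, $\chi(m)\gge n^3\pi^2$. By \eqref{eq:upper} we can choose $r\gge n$ so that $\Lambda_r$ contributes at most half of $\chi(m)$. Outside $\Lambda_r$ we have $\tau\lle\pi^2$. Hence $\tau_{\Lambda_m}(0,u)\gge\pi^2$ on a set of size $\gge n^3$, and the same holds for $\tau_G(\cdot,y)$ in $\Lambda_m(y)$. Apply Lemma \ref{lem:harnack}, with $b=y$, at $w_0,w_1,\dots,w_k$ in turn. As $n^{-10}$ is negligible against $\pi^2$, this proves \eqref{eq:domain}.

For the crossing, take $D=(-1,\lambda+1)\times(0,1)^2$, with $x$ and $y$ near $n(-\frac12,\frac12,\frac12)$ and $n(\lambda+\frac12,\frac12,\frac12)$. A path from $x$ to $y$ in $nD$ crosses the box, and also contains arms of length $n/4$ from $x$ and from $y$. These three events are independent, and $\pi(n/4)\lle\pi$.
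\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
Relation \eqref{eq:two} follows from \eqref{eq:domain}, \eqref{eq:basic} and $\pi(n/3)\lle\pi$.

The lower bound in \eqref{eq:qm} follows from independence. The upper bound for $m>n/6$ follows from $\pi(m)\lle\pi$. For $1\le m\le n/6$, apply Corollary \ref{cor:glue}(b) with $O=\partial\Lambda_n$, and Proposition \ref{prop:all} at scale $m$:
\[
\PP[\Lambda_m\lr\partial\Lambda_n]\lle\frac{m\pi(m)}{m\cdot m^3\pi(m)^2}\,m^3\pi(n/2)\lle\frac{\pi}{\pi(m)}.
\]

We turn to the volume. By \eqref{eq:upper} and Markov's inequality,
\[
\PP[|\C_0|\ge n^3\pi]\le\pi+\E|\C_0\cap\Lambda_n|/(n^3\pi)\lle\pi .
\]
For the other direction fix a small $\eps$, and let $r=n^{1-\eps}$ and $V=n^{3-2\eps}\pi$. We split according to whether $0\lr\partial\Lambda_r$:
\[
\E\big[|\C_0\cap\Lambda_n|;\ |\C_0|\le V\big]\le\sum_{|x|\le r}\tau(x)+V\pi(r)\lle n^{3-\eps}\pi^2 .
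\]
On the other hand $\E|\C_0\cap\Lambda_n|\ge\chi(n)\gge n^3\pi^2$. By Lemma \ref{lem:tight} and \eqref{eq:upper}, $|\C_0\cap\Lambda_n|\lle n^3\pi$ with overwhelming probability. Hence
\begin{equation}\label{eq:vlow}
\PP[|\C_0|\ge n^{3-2\eps}\pi(n)]\gge\pi(n).
\end{equation}
At $p_c$ we may use this at the scale $N=n^{1+3\eps}$. There $\pi(N)\gge(n/N)\pi$, so that $N^{3-2\eps}\pi(N)\ge n^3\pi$ for large $n$. We get $\PP[|\C_0|\ge n^3\pi]\gge n^{-3\eps}\pi$, and \eqref{eq:vol} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The sequence $n^3\pi(n)$ lies between $n^{2-o(1)}$ and $n^3$, and the volume tail is monotone. The first claim therefore follows by taking logarithms in \eqref{eq:two} and \eqref{eq:vol}. If $\rho<\infty$, cover $\partial\Lambda_n$ by $Cn^{2\eps}$ boxes of radius $n^{1-\eps}$. By \eqref{eq:qm}, for large $n$ each is connected to distance $n/2$ with probability at most $1/2$. By the BK inequality, the expected number of disjoint such connections is at most $1$ for each box.
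\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:xi}]
It remains to estimate the moments. Let $n=\lfloor\xi_p\rfloor$. The lower bound follows from \eqref{eq:vlow}. Put $N=n\log^2n$. By \eqref{eq:basic}, $\pi(t)\le Ct^2e^{-t/\xi_p}$, so clusters which leave $\Lambda_N$ contribute $o(1)$ to $\E|\C_0|^k$. By \eqref{eq:upper}, $\E|\C_0\cap\Lambda_N|\lle n^3\pi^2$. By Lemma \ref{lem:tight}, $|\C_0\cap\Lambda_N|\lle n^3\pi$ with overwhelming probability. Hence $\E|\C_0|^k\lle n^3\pi^2(n^3\pi)^{k-1}$. The last identity follows by eliminating $\pi$ between $k=1$ and $k=2$.
\end{proof}

\end{document}
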